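\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\Leb}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inter}{int}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1}\par\noindent}

\begin{document}

\title[John domains as Lipschitz images of the cube]{On a characterization of John domains as volume preserving Lipschitz images of the cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

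\begin{abstract}
We determine the subsets of $\R^n$, $n\ge2$, onto which an $n$-dimensional cube can be mapped by a volume preserving Lipschitz map. We prove that they are exactly the closures of John domains. The same class of sets is obtained for regular maps in the sense of David and Semmes and for Lipschitz light maps. All implications are quantitative, and no assumption on the topology of the set is needed. It follows that the uniform measure on a John domain is a Lipschitz image of the Gaussian measure on $\R^n$, whereas uniform Sobolev--Poincar\'e inequalities do not suffice to control the Lipschitz constant of such a transport.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Which sets can be parametrized by a cube? For continuous maps the answer is the Hahn--Mazurkiewicz theorem. For Lipschitz maps on an interval it is Wa\.zewski's theorem, by which the images are the continua of finite length (see \cite{AO}). For Lipschitz maps on cubes of dimension $n\ge2$ the question is a long-standing open problem, and we refer to \cite{BS,BaKe} for a discussion and for partial results.

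A basic case concerns maps which do not concentrate volume, the \emph{regular maps} of David and Semmes \cite{DS}. They may fold the cube at infinitely many scales, and their structure is delicate even when source and target have the same dimension. In this situation Bonk and Kleiner \cite{BoKl} proved that a map of bounded multiplicity is a covering over an open dense subset of its image. Dymond, Kalu\v{z}a, and Kopeck\'a \cite{DKK} showed that a regular map is locally bi-Lipschitz on an open dense set and used this to answer a question of Feige. For the larger class of \emph{Lipschitz light maps} of Cheeger and Kleiner \cite{CK} the image is known to have positive measure (see \cite{GCD}). These results describe good pieces of the image. They do not tell how the pieces are attached to each other, and they leave open which sets occur.

The same question arises in the transport of measures, since functional inequalities and transport estimates pass from a measure to its Lipschitz images. By Caffarelli's theorem \cite{Caf} every measure which is more log-concave than the Gaussian is a contraction of it, and there are many variants under convexity or semiconvexity assumptions (see e.g.\ \cite{MS}). Volume preserving Lipschitz homeomorphisms between balls and suitable star-shaped domains were constructed by Fonseca and Parry \cite{FP}. A domain with fractal boundary or with holes, however, cannot be reached by a Lipschitz homeomorphism of the closed cube.

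We show that both questions are answered by the \emph{John domains} \cite{John,MaSa}. In such a domain every point is joined to a fixed center by a curve whose distance from the boundary is at least proportional to the length traveled (see Definition \ref{def:john}). The three classes of maps in the following theorem are defined precisely in Definition \ref{def:maps}.

\begin{theorem}\label{th:main}
Let $n\ge2$. For a set $E\subset\R^n$ the following are equivalent.
\begin{itemize}
\item[(i)] $E$ is the closure of a John domain.
\item[(ii)] $E$ is the image of a cube in $\R^n$ under a volume preserving Lipschitz map.
\item[(iii)] $E$ is the image of a cube in $\R^n$ under a regular map.
\item[(iv)] $E$ is the image of a cube in $\R^n$ under a Lipschitz light map.
\end{itemize}
The constant in each of the conditions can be controlled in terms of $n$ and the constant in any other one.
\end{theorem}

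For instance, a square can be mapped onto the region enclosed by Koch's snowflake, or onto an infinitely connected John domain together with its boundary, by a Lipschitz map which takes area to area. In the other direction, however a cube is folded by a regular map, the interior of the image is connected, and any two large balls in it are joined by a wide corridor.

John domains are known to be characterized by the Sobolev--Poincar\'e inequality within the class of domains with a separation property, by a theorem of Buckley and Koskela \cite{BuKo}. Some such assumption is needed there, because small holes do not affect the inequality. Theorem \ref{th:main} needs none. In particular, it exhibits an obstruction to Lipschitz transport which is invisible to Sobolev--Poincar\'e inequalities (see Example \ref{ex:sieve}).

The theorem does not describe the images of arbitrary Lipschitz maps, which may have external cusps, and it does not treat targets of higher dimension. Both of these problems are left open here.

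The proof has two independent parts. To show that the image of a Lipschitz light map $f$ satisfies the John condition, we approximate the identity of the cube by a map which locally factors through $f$. This is a version of the canonical map into the nerve of a cover, used in dimension theory to find stable values of light maps (cf.\ \cite{BoKl}). The additional point is that we obtain a \emph{connected} set of such values. Over a small ball which is not entirely covered by $f$ all local degrees vanish, and by Stokes' theorem a wall of such balls cannot separate the image.

For the converse we organize the Whitney cubes of the domain in a tree and reproduce the tree by nested boxes in the cube. Nested constructions of surjective maps go back to Kaufman \cite{Kau} (see also \cite{HT}). Here the boundaries of the boxes cannot be collapsed to points, as this would concentrate volume. We instead map them affinely, join them by folded piecewise affine maps, and correct the volume by elementary deformations similar to those in \cite{McM,RY}.

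Section \ref{sec:prelim} contains the definitions and quantitative versions of the two main implications. Section \ref{sec:light} deals with light maps and Section \ref{sec:vol} with the construction of volume preserving maps. In Section \ref{sec:final} we complete the proof of Theorem \ref{th:main} and give applications.

\section{Preliminaries}\label{sec:prelim}

Throughout, $n\ge2$. Cubes are closed and parallel to the axes, and $\ell(P)$ is the side length of a cube $P$.

\subsection{John domains}

\begin{definition}\label{def:john}
Let $0<\varrho<1$. A bounded domain $\Omega\subset\R^n$ is a $\varrho$-John domain with center $p\in\Omega$ if every $x\in\Omega$ is joined to $p$ by a rectifiable curve $\gamma:[0,l]\to\Omega$, parametrized by arc length and starting at $x$, with $\dist(\gamma(t),\partial\Omega)\ge\varrho t$ for all $t\in[0,l]$.
\end{definition}

Let $\W$ be a Whitney decomposition of $\Omega$ (see \cite[Chapter VI]{Stein}). This is a family of dyadic cubes with disjoint interiors and union $\Omega$ such that
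\begin{equation}\label{eq:whitney}
\diam P\le\dist(P,\partial\Omega)\le4\diam P\qquad\text{for all }P\in\W.
\end{equation}
Two distinct cubes are \emph{neighbors} if they intersect. Neighbors have comparable side lengths, and each cube has at most $C(n)$ neighbors. Tree structures as in the next lemma are known (see e.g.\ \cite{LG}). We include a short proof.

\begin{lemma}\label{lem:tree}
Let $\Omega$ be a $\varrho$-John domain. Then $\W$ is the vertex set of a rooted tree such that every cube $P$ other than the root $P_0$ is a neighbor of its parent $P^*$, and all descendants of any $P\in\W$ are contained in the $C\ell(P)$-neighborhood of $P$, where $C=C(n,\varrho)$.
\end{lemma}

\begin{proof}
Let $P_0\in\W$ contain the center $p$. For $P\in\W$ let $\lambda(P)$ be the infimum of $\sum_i 1/\ell(P^i)$ over all finite chains $P=P^0,\ldots,P^k=P_0$ in which consecutive cubes are neighbors. We claim that for some $M=M(n,\varrho)\ge2$
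\begin{equation}\label{eq:lambda}
1/\ell(P)\le\lambda(P)\le M/\ell(P).
\end{equation}
The lower bound is clear. Let $\gamma$ be a curve as in Definition \ref{def:john} starting at the midpoint $x$ of $P$. Then
$$\dist(\gamma(t),\partial\Omega)\ge\max\{\varrho t,\ell(P)-t\}\ge\varrho\,\ell(P)/2 .$$
If $P'\in\W$ contains $\gamma(t)$, the left side is at most $5\diam P'$ by \eqref{eq:whitney}. Hence $\ell(P')\ge c(n)\varrho\,\ell(P)$, and $P'$ lies within distance $C(n)\varrho^{-1}\ell(P')$ of $x$. Therefore $\gamma$ meets at most $C(n)\varrho^{-n}$ cubes of each dyadic size. The cubes meeting $\gamma$ contain a chain from $P$ to $P_0$, and summation over the sizes gives \eqref{eq:lambda}.

For $P\ne P_0$ let $P^*$ be a neighbor of $P$ on which $\lambda$ is smallest. Then
$$\lambda(P^*)=\lambda(P)-1/\ell(P)\le(1-1/M)\lambda(P).$$
As $\lambda\ge1/\ell(P_0)$, passing to parents leads to $P_0$ after finitely many steps, so we have defined a tree. If $P'$ lies $j$ generations below $P$, then \eqref{eq:lambda} yields $\ell(P')\le M(1-1/M)^j\ell(P)$. Summing the diameters along the branch from $P$ to $P'$, we find that $P'$ lies within distance $\sqrt n M^2\ell(P)$ of $P$.
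\end{proof}

\subsection{Formulation of the quantitative results}

\begin{definition}\label{def:maps}
Let $Q\subset\R^n$ be a cube, let $f:Q\to\R^n$ be a nonconstant Lipschitz map with $L=\Lip f$, and let $K\ge1$.
\begin{itemize}
\item[(i)] $f$ is volume preserving if $|f^{-1}(A)|=|A\cap f(Q)|$ for all Borel sets $A\subset\R^n$.
\item[(ii)] $f$ is $K$-regular if $L^n|f^{-1}(A)|\le K|A|$ for all Borel sets $A\subset\R^n$.
\item[(iii)] $f$ is $K$-light if $L\diam Z\le K\diam f(Z)$ for all compact connected sets $Z\subset Q$.
\end{itemize}
We call $f$ regular, respectively Lipschitz light, if {\rm(ii)}, respectively {\rm(iii)}, holds for some $K$.
\end{definition}

For maps on a cube, (ii) and (iii) are reformulations of the definitions in \cite{DS} and \cite{CK}. Both are invariant under scaling of the source and of the target. The map in (i) need not be injective. We will prove the following two statements.

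\begin{theorem}\label{th:light}
Let $f:Q\to\R^n$ be $K$-light. Then the interior of $f(Q)$ is a $cK^{-2n}$-John domain, where $c=c(n)>0$, and its closure is $f(Q)$.
\end{theorem}

\begin{theorem}\label{th:param}
For each $\varrho\in(0,1)$ there is $\Lambda=\Lambda(n,\varrho)$ with the following property. If $\Omega\subset\R^n$ is a $\varrho$-John domain and $Q$ is a cube with $|Q|=|\Omega|$, then $|\partial\Omega|=0$, and there is a volume preserving map $f:Q\to\R^n$ with $f(Q)=\overline\Omega$ and $\Lip f\le\Lambda$.
\end{theorem}

Our proof of Theorem \ref{th:param} involves a compactness argument and gives no explicit value of $\Lambda$. The next example illustrates what Theorem \ref{th:light} excludes.

\begin{example}\label{ex:sieve}
For $k\ge2$ divide the slab $[0,1]^{n-1}\times[\frac12-\frac1{2k},\frac12+\frac1{2k}]$ into $k^{n-1}$ cubes of side $1/k$. Let $\Omega_k$ be obtained from $(0,1)^n$ by removing from each of them the concentric cube of side $1/(3k)$.

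Let $1\le p<n$ and $u\in W^{1,p}(\Omega_k)$. In each of the small cubes we may subtract the mean of $u$, apply a fixed rescaled extension operator, and add the mean again. This extends $u$ to $(0,1)^n$ and increases $\|\nabla u\|_{L^p}$ by a factor independent of $k$. Thus the domains $\Omega_k$ satisfy the Sobolev--Poincar\'e inequalities with uniform constants.

On the other hand, all points of $\Omega_k\cap\{x_n=\frac12\}$ lie within distance $\sqrt n/k$ of $\partial\Omega_k$. Considering a point at distance $\frac14$ from this hyperplane, on the side opposite to the center, we see that $\Omega_k$ is not a $\varrho$-John domain for $\varrho>4\sqrt n/k$. By Theorem \ref{th:light} and Lemma \ref{lem:reglight} below, every volume preserving map of a cube onto $\overline{\Omega_k}$ has Lipschitz constant at least $c(n)k^{1/(2n^2)}$.
\end{example}

\subsection{Notation}

We write $B(x,r)$ and $\overline B(x,r)$ for open and closed balls, $\Leb_D$ for the restriction of Lebesgue measure to a set $D$, and $f_\#\mu$ for the image of a measure $\mu$ under a map $f$. A \emph{box} is a product of $n$ nondegenerate compact intervals. For boxes $H,I$ we denote by $A_{H,I}$ the affine map with positive diagonal linear part which takes $H$ onto $I$. A \emph{step function} is a function which takes finitely many values, all positive, and is locally constant outside a finite union of hyperplanes.

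We use the following standard properties of the Brouwer degree (see \cite{FG}). Let $V\subset\R^n$ be open and bounded and let $f:\overline V\to\R^n$ be Lipschitz. Then $\deg(f,V,\cdot)$ is locally constant on $\R^n\setminus f(\partial V)$, vanishes outside $f(\overline V)$, and is invariant under homotopies which avoid the given value on $\partial V$. Moreover,
\begin{equation}\label{eq:degree}
\int_V f^*\omega=\int_{\R^n}\deg(f,V,\cdot)\,\omega
\end{equation}
for every continuous $n$-form $\omega$ with compact support in $\R^n\setminus f(\partial V)$.

\section{Light maps}\label{sec:light}

\subsection{Properties of light maps}

We begin with the well-known fact that regular maps are light.

\begin{lemma}\label{lem:reglight}
Every $K$-regular map $f:Q\to\R^n$ is $CK$-light, where $C=C(n)$.
\end{lemma}

\begin{proof}
We may assume $\Lip f=1$. Let $Z\subset Q$ be compact and connected, $d=\diam Z$, and $r>\diam f(Z)$. It suffices to show $d\le CKr$, and we may assume $r<d$. Let $z_0\in Z$ be an endpoint of a diameter. By connectedness there are $z_i\in Z$ with $|z_i-z_0|=2ir$ for all integers $0\le i\le d/(2r)$. The sets $Q\cap B(z_i,r)$ are disjoint, have measure at least $c(n)r^n$, and are mapped into $B(f(z_0),2r)$. Hence $c(n)r^n\,d/(2r)\le K|B(0,2r)|$.
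\end{proof}

The following lemma is the central step of this section. For a map $f$ defined on a cube $R$ we set
$$d_R(y)=\dist\big(y,\R^n\setminus f(R)\big),\qquad y\in\R^n.$$

\begin{lemma}\label{lem:key}
Let $R$ be a cube, $f:R\to\R^n$ Lipschitz, and $\eps,\delta>0$. Suppose that for all compact connected $Z\subset R$
\begin{equation}\label{eq:epsdelta}
\diam f(Z)\le6\eps\quad\Rightarrow\quad\diam Z\le\delta .
\end{equation}
Let $a,b\in R$ have distance greater than $3\delta$ from $\partial R$. Then some connected component of the open set $U=\{d_R>\eps/2\}$ meets both $f(\overline B(a,2\delta))$ and $f(\overline B(b,2\delta))$.
\end{lemma}

\begin{proof}
Let $G=\{d_R\ge\eps\}$, which is a compact subset of $U$, and let $T$ be the closed $\delta$-neighborhood of the segment $[a,b]$. The components of the preimage of an open ball of radius at most $3\eps$ are relatively open in $R$, and they have diameter at most $\delta$ by \eqref{eq:epsdelta}.

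\step{Step 1: An approximation of the identity which locally factors through $f$}
Cover $f(R)$ by finitely many balls $B(y_i,\eps)$ and choose smooth functions $\psi_i\ge0$ with compact support in these balls such that $\sum_i\psi_i=1$ on $f(R)$. Select one point in each component of $f^{-1}(B(y_i,3\eps))$. For $x\in f^{-1}(B(y_i,3\eps))$ let $\pi_i(x)$ be the selected point of the component containing $x$. Define
$$g(x)=\sum\nolimits_i\psi_i(f(x))\,\pi_i(x),\qquad x\in R,$$
where terms with $\psi_i(f(x))=0$ are omitted. Since the maps $\pi_i$ are locally constant, $g$ is locally Lipschitz and hence Lipschitz. Moreover,
\begin{equation}\label{eq:close}
|g(x)-x|\le\delta\qquad\text{for all }x\in R.
\end{equation}

Let $y\in\R^n$ and let $V$ be a component of $f^{-1}(B(y,\eps))$. If $\psi_i\circ f$ does not vanish identically on $V$, then $B(y,\eps)\subset B(y_i,3\eps)$, so $\pi_i$ is constant on $V$. Consequently,
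\begin{equation}\label{eq:factor}
g=h_V\circ f\ \text{ on }V\qquad\text{for a smooth map }h_V:\R^n\to\R^n.
\end{equation}

\step{Step 2: A vanishing property}
Let $\alpha,\beta$ be smooth forms on $\R^n$ whose degrees add up to $n$, with $\supp\alpha\subset T$. Set $Y=\supp\beta\cap f(g^{-1}(\supp\alpha))$. We show
\begin{equation}\label{eq:vanish}
Y\cap G=\emptyset\quad\Rightarrow\quad\int_R f^*\beta\wedge g^*\alpha=0 .
\end{equation}
The set $Y$ is compact, and the integrand vanishes outside $f^{-1}(Y)$. By a partition of unity near $Y$ it is enough to prove that the integral is zero when $\beta$ has compact support in a ball $B(y,\eps)$ with $y\notin G$. Such a ball contains a point outside $f(R)$.

The integral is the sum of the integrals over the countably many components $V$ of $f^{-1}(B(y,\eps))$. Only those with $g(V)\cap T\ne\emptyset$ contribute. By \eqref{eq:close} and $\diam V\le\delta$, the closure of such a component lies within distance $3\delta$ of $[a,b]$ and thus in the interior of $R$. Hence $V$ is open in $\R^n$ and $f(\partial V)\cap B(y,\eps)=\emptyset$. It follows that $\deg(f,V,\cdot)$ is constant on $B(y,\eps)$. The constant is zero since the ball is not contained in $f(R)$. Now \eqref{eq:factor} and \eqref{eq:degree} give
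$$\int_V f^*\beta\wedge g^*\alpha=\int_V f^*(\beta\wedge h_V^*\alpha)=0,$$
which proves \eqref{eq:vanish}.

\step{Step 3: Conclusion}
Let $\zeta$ be smooth with support in $B(0,\delta)$ and $\int\zeta=1$. Put $\omega_a=\zeta(z-a)\,dz$ and $\omega_b=\zeta(z-b)\,dz$. The vector field
$$z\mapsto(b-a)\int_0^1\zeta\big(z-a-t(b-a)\big)\,dt$$
has divergence $\zeta(z-a)-\zeta(z-b)$. Thus there is a smooth $(n-1)$-form $\alpha$ with $\supp\alpha\subset T$ and $d\alpha=\omega_a-\omega_b$. By \eqref{eq:close} the affine homotopy between $g$ and the identity avoids $T$ on $\partial R$. Hence $g$ has degree one over $T$, and
\begin{equation}\label{eq:one}
\int_R g^*\omega_a=1 .
\end{equation}
For every smooth function $\varphi$ on $\R^n$ the form $(\varphi\circ f)\,g^*\alpha$ vanishes near $\partial R$. Stokes' theorem, applied to smooth approximations of $f$ and $g$, therefore yields
\begin{equation}\label{eq:stokes}
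\int_R f^*d\varphi\wedge g^*\alpha+\int_R(\varphi\circ f)\,g^*\omega_a-\int_R(\varphi\circ f)\,g^*\omega_b=0 .
\end{equation}

Let $U_a$ be the union of all components of $U$ which meet $f(\overline B(a,2\delta))$, and suppose that $U_a$ does not meet $f(\overline B(b,2\delta))$. The sets $G\cap U_a$ and $G\setminus U_a$ are compact and disjoint, possibly empty. Choose $\varphi$ equal to $1$ near the first and equal to $0$ near the second. Then
\begin{itemize}
\item $\supp d\varphi$ is disjoint from $G$,
\item $\supp(1-\varphi)$ is disjoint from $G\cap f(\overline B(a,2\delta))$,
\item $\supp\varphi$ is disjoint from $G\cap f(\overline B(b,2\delta))$.
\end{itemize}
By \eqref{eq:close} we have $g^{-1}(\supp\omega_a)\subset\overline B(a,2\delta)$, and likewise for $b$. Thus \eqref{eq:vanish} shows that the first and the third integral in \eqref{eq:stokes} vanish and that $\int_R(1-\varphi\circ f)\,g^*\omega_a=0$. By \eqref{eq:one} the second integral in \eqref{eq:stokes} equals $1$. This is a contradiction.
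\end{proof}

\subsection{Construction of John curves}

We apply Lemma \ref{lem:key} twice in each subcube, first to find a large ball in its image and then, at a finer scale, to connect two given balls.

\begin{proof}[Proof of Theorem \ref{th:light}]
We may assume $\Lip f=1$. Then \eqref{eq:epsdelta} holds on every cube $R\subset Q$ whenever $\delta=6K\eps$. The constants $c,C$ in this proof depend only on $n$. Let $R\subset Q$ be a cube, $r=\ell(R)$, and $\eta=1/(96K)$.

\step{Step 1: Large balls}
Let $a=b$ be the midpoint of $R$, $\delta=r/8$, and $\eps=r/(48K)$. By Lemma \ref{lem:key} the set $\{d_R>\eps/2\}$ is not empty. We can therefore fix a point $y_R$ with
\begin{equation}\label{eq:ball}
d_R(y_R)\ge\eta r .
\end{equation}

\step{Step 2: Corridors}
Let $s=\eta r/2$ and let $y,y'$ satisfy $d_R(y),d_R(y')\ge s$. We claim that they are joined by a polygonal curve $\Gamma$ with
\begin{equation}\label{eq:corridor}
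\operatorname{length}(\Gamma)\le CK^{2n-2}r,\qquad d_R\ge cK^{-2}r\ \text{ on }\Gamma .
\end{equation}
Set $\delta=s/(12\sqrt n)$ and $\eps=\delta/(6K)$, so that $\eps=cK^{-2}r$. Choose $x\in R$ with $f(x)=y$. Let $a$ be the point nearest to $x$ in the cube of side $r-8\delta$ concentric with $R$. Then $\dist(a,\partial R)\ge4\delta$ and $|a-x|\le4\sqrt n\,\delta$. Hence
$$f(\overline B(a,2\delta))\subset\overline B(y,6\sqrt n\,\delta)=\overline B(y,s/2)\subset\{d_R>\eps/2\}.$$
Define $b$ from $y'$ in the same way. By Lemma \ref{lem:key} the points $y,y'$ lie in the same component $U_0$ of $\{d_R>\eps/2\}$.

Take a maximal subset of $U_0$ with mutual distances at least $\eps/8$. As $\diam f(R)\le\sqrt n\,r$, it has at most $C(r/\eps)^n$ points. The open balls of radius $\eps/8$ about these points cover the connected set $U_0$. Thus there is a chain of distinct balls, each meeting the next, such that the first contains $y$ and the last contains $y'$. Let $\Gamma$ pass through $y$, the centers of these balls, and $y'$. Its vertices lie in $U_0$ and its edges are shorter than $\eps/4$. Therefore $d_R\ge\eps/4$ on $\Gamma$, and its length is at most $C\eps(r/\eps)^n$. This is \eqref{eq:corridor}.

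\step{Step 3: The John condition}
Let $x\in Q$. Choose cubes $Q=R_0\supset R_1\supset\ldots$ containing $x$ with side lengths $r_j=2^{-j}\ell(Q)$. As $d_{R_j}\ge d_{R_{j+1}}$, by \eqref{eq:ball} we can apply Step 2 in $R_j$ to the points $y_{R_{j+1}}$ and $y_{R_j}$. Denote the resulting curve by $\Gamma_j$. Since $y_{R_j}\in f(R_j)$, these points converge to $f(x)$. The curves $\Gamma_j$ thus combine to a rectifiable curve $\gamma$ from $f(x)$ to $y_Q$, which we parametrize by arc length. On the part corresponding to $\Gamma_j$, \eqref{eq:corridor} gives $t\le CK^{2n-2}r_j$ and
$$d_Q(\gamma(t))\ge cK^{-2}r_j\ge cK^{-2n}t .$$
Hence $\gamma(t)$ lies in $\Omega=\inter f(Q)$ for $t>0$. This shows that $\Omega$ is connected and dense in $f(Q)$. As $d_Q=\dist(\cdot,\partial\Omega)$ on $\Omega$, it also shows that $\Omega$ is a $cK^{-2n}$-John domain with center $y_Q$.
\end{proof}

\section{Volume preserving maps}\label{sec:vol}

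\subsection{Maps on perforated cubes}

The first lemma allows us to redistribute mass inside a polyhedron without changing boundary values.

\begin{lemma}\label{lem:mass}
Let $D\subset\R^n$ be a compact polyhedron which is the closure of its interior, and let the interior be connected. Fix a triangulation of $D$ and $\kappa\ge1$. Then there is a constant $C$ with the following property. If $u,v:D\to[1/\kappa,\kappa]$ are constant on each open $n$-simplex and $\int_Du=\int_Dv$, there is a $C$-Lipschitz homeomorphism $h$ of $\R^n$ which is the identity outside $\inter D$ and satisfies $h_\#(u\Leb_D)=v\Leb_D$.
\end{lemma}

\begin{proof}
The constants may depend on the triangulation and on $\kappa$.

\step{Step 1: Two simplices}
Suppose first that $u=v$ outside two $n$-simplices $\sigma_+,\sigma_-$ with a common facet. Fix an $(n-1)$-simplex $\Delta\subset\R^{n-1}$ with barycenter $0$. The convex hull of $\Delta\times\{0\}$ and the points $(0,\pm1)$ has the form
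$$\Sigma=\{(x',t):x'\in\Delta,\ |t|\le q(x')\},$$
where $q$ is Lipschitz and vanishes exactly on $\partial\Delta$. There is a homeomorphism of $\sigma_+\cup\sigma_-$ onto $\Sigma$ which maps $\sigma_\pm$ affinely onto $\Sigma\cap\{\pm t\ge0\}$. It transforms the two measures into measures with constant densities $u_\pm$ and $v_\pm$ on the two halves of $\Sigma$. These numbers lie between two positive constants, and $u_++u_-=v_++v_-$.

Let $k$ be the increasing bijection of $[-1,1]$ which takes the measure with density $u_\pm$ on $\{\pm s>0\}$ to the one with density $v_\pm$. It is piecewise affine with bounded slopes. Consider
$$(x',t)\mapsto\big(x',\,q(x')\,k(t/q(x'))\big),$$
understood as the identity where $q=0$. This is a homeomorphism of $\Sigma$ which fixes $\partial\Sigma$. With $s=t/q(x')$, the derivatives of its last component are $k'(s)$ and $(k(s)-sk'(s))\nabla q$, so it is $C$-Lipschitz. It takes the first measure to the second, since it does so on every vertical segment.

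We transfer this map back to $\sigma_+\cup\sigma_-$ and extend it by the identity. The result is continuous, and it is $C$-Lipschitz on $\sigma_+$, on $\sigma_-$, and on the complement. Hence it is $C$-Lipschitz on $\R^n$.

\step{Step 2: The general case}
Consider the graph whose vertices are the $n$-simplices and whose edges are the common facets. It is connected, because $\inter D$ remains connected when the $(n-2)$-skeleton is removed. Using a spanning tree we write $v-u=\sum_e b_e$. Here $b_e$ is supported on the two simplices of the edge $e$, is constant on each of them, has integral zero, and satisfies $|b_e|\le C$.

Fix an integer $N\le C$ with $\sum_e\|b_e\|_\infty/N\le1/(2\kappa)$. Starting from $u$, add the functions $b_e/N$ one after another, and do this $N$ times. After each full round the density is a convex combination of $u$ and $v$. Hence all intermediate densities take values in $[1/(2\kappa),2\kappa]$. Each addition is realized by Step 1, and $h$ is the composition of this bounded number of maps.
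\end{proof}

We now construct the building block of the parametrization. Let $H_0=[0,1]^n$ and $\theta>0$. A tuple of boxes $H_1,\ldots,H_k\subset H_0$, $k\ge0$, is called \emph{$\theta$-admissible} if their side lengths, their mutual distances, and their distances from $\partial H_0$ are all at least $\theta$.

\begin{lemma}\label{lem:block}
Let $S$ be a cube, $w$ a step function on $S$, $I_0,\ldots,I_k\subset S$ boxes, and $\theta>0$. Then there is a constant $C$ such that for each $\theta$-admissible tuple $H_1,\ldots,H_k$ there is a $C$-Lipschitz map $\phi:H_0\to S$ with the following properties.
\begin{itemize}
\item[(i)] $\phi=A_{H_0,I_0}$ on $\partial H_0$, and $\phi=A_{H_i,I_i}$ on $H_i$ for $1\le i\le k$.
\item[(ii)] For $D=H_0\setminus\bigcup_{i=1}^k\inter H_i$ the measure $\phi_\#\Leb_D$ is a constant multiple of $w\Leb_S$.
\end{itemize}
\end{lemma}

\begin{proof}
The $\theta$-admissible tuples form a compact set, when boxes are described by their corners. It therefore suffices to fix one tuple $H_1,\ldots,H_k$ and to find a constant which works for all tuples sufficiently close to it.

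\step{Step 1: A nondegenerate piecewise affine map}
Choose a further box $H_{k+1}\subset\inter D$ and set $I_{k+1}=S$. Let $F$ be the disjoint union of $\partial H_0$ and $H_1,\ldots,H_{k+1}$. Define $\psi$ on $F$ by $A_{H_0,I_0}$ on $\partial H_0$ and by $A_{H_i,I_i}$ on $H_i$, $1\le i\le k+1$.

Triangulate $H_0$ so that $F$ is a subcomplex. After one barycentric subdivision, each simplex meets $F$ in a single face or not at all. On such a face $\psi$ is affine and injective. We send the vertices outside $F$ to points of $\inter S$ and extend $\psi$ affinely on each simplex. On every $n$-simplex $\det\nabla\psi$ is a polynomial in the chosen points which is not identically zero. A generic choice thus gives $\det\nabla\psi\ne0$ on all $n$-simplices. We have $\psi(H_0)\subset S$ by convexity, and $\psi(D)=S$ because $H_{k+1}\subset D$.

The number $N(y)$ of preimages of $y$ in $D$ is a step function on $S$. Hence
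$$u=|\det\nabla\psi|\,\frac{w\circ\psi}{N\circ\psi}$$
agrees almost everywhere with a step function on $D$. By the change of variables formula
\begin{equation}\label{eq:push}
\psi_\#(u\Leb_D)=w\Leb_S .
\end{equation}
Fix a triangulation $\mathcal T$ of $H_0$ such that $H_1,\ldots,H_k$ are subcomplexes and $u$ is constant on each open $n$-simplex in $D$.

\step{Step 2: Nearby tuples and correction of the volume}
Let $H_1',\ldots,H_k'$ be another tuple and $D'$ the corresponding perforated cube. Let $\chi$ be affine on the simplices of $\mathcal T$, equal to $A_{H_i,H_i'}$ at the vertices in $H_i$, $1\le i\le k$, and equal to the identity at all other vertices and outside $H_0$. If the two tuples are close enough, then $\Lip(\chi-\mathrm{id})\le\frac12$. In this case $\chi$ is a homeomorphism of $\R^n$ with $\Lip\chi^{-1}\le2$. It agrees with $A_{H_i,H_i'}$ on $H_i$ and maps $D$ onto $D'$. Moreover,
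$$(\chi^{-1})_\#\Leb_{D'}=\det\nabla\chi\,\Leb_D ,$$
where $\det\nabla\chi$ is constant on the open $n$-simplices of $\mathcal T$ and takes values in $[2^{-n},2^n]$.

Since $n\ge2$, the interior of $D$ is connected. Lemma \ref{lem:mass} provides a map $h$ which takes $\det\nabla\chi\,\Leb_D$ to the multiple of $u\Leb_D$ with the same mass. Its Lipschitz constant is bounded independently of the tuple $H_1',\ldots,H_k'$, and it is the identity outside $\inter D$. By \eqref{eq:push} the map $\phi=\psi\circ h\circ\chi^{-1}$ satisfies (i) and (ii) for the tuple $H'_1,\ldots,H'_k$.
\end{proof}

\subsection{Parametrization of John domains}

\begin{proof}[Proof of Theorem \ref{th:param}]
We use the tree of Lemma \ref{lem:tree}. The constants $c,C,c_0,\theta$ in this proof are positive and depend only on $n$ and $\varrho$.

\step{Step 1: Decomposition of the measure}
For $P\in\W$ let $S_P$ be the concentric cube of side $\frac98\ell(P)$. By \eqref{eq:whitney} we have $S_P\subset\Omega$ and
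$$\tfrac{15}{16}\diam P\le\dist(y,\partial\Omega)\le\tfrac{81}{16}\diam P\qquad\text{for }y\in S_P .$$
Thus $S_P\cap S_{P'}\ne\emptyset$ implies $\frac14\le\ell(P')/\ell(P)\le4$, and the cubes $S_P$ have bounded overlap. Define
$$w=\Big(\sum\nolimits_{P\in\W}1_{S_P}\Big)^{-1}\ \text{ on }\Omega,\qquad m_P=\int_{S_P}w .$$
Then
\begin{equation}\label{eq:sum}
\sum\nolimits_{P\in\W}w\Leb_{S_P}=\Leb_\Omega .
\end{equation}
Let $V_P$ be the sum of $m_{P'}$ over $P'=P$ and all descendants $P'$ of $P$. In particular $V_{P_0}=|\Omega|$. As $m_{P'}$ is comparable to $|P'|$, Lemma \ref{lem:tree} gives
\begin{equation}\label{eq:comparable}
c\,\ell(P)^n\le m_P\le V_P\le C\ell(P)^n .
\end{equation}
Finally, set $I_{P_0}=S_{P_0}$ and $I_P=S_P\cap S_{P^*}$ for $P\ne P_0$. These sets are boxes since $P$ and $P^*$ intersect.

\step{Step 2: Nested boxes}
We define boxes $R_P\subset Q$ with $|R_P|=V_P$, starting with $R_{P_0}=Q$. Suppose that $R_P$ is given and that $P$ has children $P_1,\ldots,P_k$, $k\ge1$. Put
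$$t_i=\frac{V_{P_i}}{V_{P_1}+\ldots+V_{P_k}},\qquad\tau=\Big(\frac{V_{P_1}+\ldots+V_{P_k}}{V_P}\Big)^{1/n}=\Big(1-\frac{m_P}{V_P}\Big)^{1/n}.$$
By \eqref{eq:comparable} we have $t_i\ge c_0$ and $c_0\le\tau\le1-c_0$. Cut $R_P$ perpendicularly to a longest edge into $k$ slabs of volume $t_iV_P$. Let $R_{P_i}$ be the $i$-th slab, shrunk about its midpoint by the factor $\tau$. Then $|R_{P_i}|=V_{P_i}$.

If the shortest edge of $R_P$ is at least $c_0$ times its longest edge, the same holds for the slabs. By induction it holds for all boxes $R_P$. In view of \eqref{eq:comparable}, all edges of $R_P$ therefore have length between $c\,\ell(P)$ and $C\ell(P)$. Moreover, $A_{R_P,H_0}$ maps $R_{P_1},\ldots,R_{P_k}$ to a $\theta$-admissible tuple.

Let $D_P=R_P\setminus\bigcup_i\inter R_{P_i}$, with $D_P=R_P$ if $P$ has no children. These sets overlap only in null sets, and $|D_P|=m_P$. As $\sum_Pm_P=|\Omega|=|Q|$, they cover almost all of $Q$.

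\step{Step 3: The map on one box}
Fix $P\in\W$ and apply the homothety which takes $P$ to $[0,1]^n$. The cubes $P'$ with $S_{P'}\cap S_P\ne\emptyset$ become cubes with vertices in a fixed bounded subset of $\frac14\Z^n$. Consequently, after this normalization there are only finitely many possibilities, depending on $n$ alone, for the data
$$S_P,\qquad w|_{S_P},\qquad I_P,\,I_{P_1},\ldots,I_{P_k}\subset S_P .$$
We apply Lemma \ref{lem:block} to the normalized data, precompose with $A_{R_P,H_0}$, and undo the homothety. This yields a map $f_P:R_P\to S_P$ with $\Lip f_P\le\Lambda$, where $\Lambda=\Lambda(n,\varrho)$, and
\begin{equation}\label{eq:fP}
\begin{gathered}
f_P=A_{R_P,I_P}\ \text{ on }\partial R_P,\qquad f_P=A_{R_{P_i},I_{P_i}}\ \text{ on }R_{P_i},\\
(f_P)_\#\Leb_{D_P}=w\Leb_{S_P}.
\end{gathered}
\end{equation}
The constant factor in the last identity equals one because $|D_P|=m_P$.

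\step{Step 4: Passage to the limit}
Let $f^0=f_{P_0}$. Define $f^j$ from $f^{j-1}$ by replacing it with $f_P$ on each of the finitely many disjoint boxes $R_P$ with $P$ in generation $j$. By \eqref{eq:fP} the values on $\partial R_P$ do not change. Splitting segments at the boundaries of these boxes, we see inductively that $\Lip f^j\le\Lambda$.

On $D_P$ we have $f^j=f_P$ for all large $j$. The union of the sets $D_P$ is dense in $Q$, so $f^j$ converges uniformly to a $\Lambda$-Lipschitz map $f$. By \eqref{eq:fP} and \eqref{eq:sum},
$$f_\#\Leb_Q=\sum\nolimits_P(f_P)_\#\Leb_{D_P}=\Leb_\Omega .$$
The support of the left side is $f(Q)$, whence $f(Q)=\overline\Omega$. The set $f^{-1}(\partial\Omega)$ is negligible, and so is its Lipschitz image $\partial\Omega$. Thus $\Leb_\Omega=\Leb_{f(Q)}$, and $f$ is volume preserving.
\end{proof}

\section{Proof of the main result and applications}\label{sec:final}

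\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{th:main}]
Theorem \ref{th:param} gives (i) $\Rightarrow$ (ii). A volume preserving map with Lipschitz constant $L$ is $L^n$-regular, so (ii) $\Rightarrow$ (iii). The implication (iii) $\Rightarrow$ (iv) is Lemma \ref{lem:reglight}, and (iv) $\Rightarrow$ (i) is Theorem \ref{th:light}. In each step the new constant depends only on $n$ and the previous one.
\end{proof}

\subsection{A generalization and applications}

The class of John domains is clearly invariant under bi-Lipschitz maps. Combining the two directions of Theorem \ref{th:main}, we can dispense with injectivity.

\begin{theorem}
Let $\Omega\subset\R^n$ be a $\varrho$-John domain and $L,K>0$. Let $g:\overline\Omega\to\R^n$ be $L$-Lipschitz with $L^n|g^{-1}(A)|\le K|A|$ for all Borel sets $A$. Then $g(\overline\Omega)$ is the closure of a $\varrho'$-John domain, where $\varrho'=\varrho'(n,\varrho,K)$.
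\end{theorem}

\begin{proof}
With $f$ as in Theorem \ref{th:param}, the map $g\circ f$ is $\Lambda^nK$-regular and has image $g(\overline\Omega)$. Apply Lemma \ref{lem:reglight} and Theorem \ref{th:light}.
\end{proof}

Next we consider transport from the standard Gaussian measure $\mu_n$ on $\R^n$.

\begin{corollary}\label{cor:gauss}
{\rm(i)} If $\Omega$ is a $\varrho$-John domain with $|\Omega|=1$, then $\Leb_\Omega=T_\#\mu_n$ for a map $T:\R^n\to\R^n$ with $\Lip T\le\Lambda(n,\varrho)$.

{\rm(ii)} Let $E\subset\R^n$ be closed with $|E|=1$, and let $\Leb_E=T_\#\mu_n$ for an $L$-Lipschitz map $T$. Then for each $\vartheta\in(0,1)$ the set $E$ contains a $\varrho$-John domain of measure at least $1-\vartheta$, where $\varrho=\varrho(n,L,\vartheta)$.
\end{corollary}

\begin{proof}
(i) The Gaussian distribution function, applied in each coordinate, is a $1$-Lipschitz map which takes $\mu_n$ to $\Leb_{[0,1]^n}$. Compose it with the map of Theorem \ref{th:param}.

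(ii) Let $Q$ be the cube centered at the origin with $\mu_n(Q)=1-\vartheta$. On $Q$ the density of $\mu_n$ is at least some $c=c(n,\vartheta)>0$. Hence $c\,|Q\cap T^{-1}(A)|\le|A|$ for all Borel sets $A$, so $T|_Q$ is regular with a constant depending only on $n,L,\vartheta$. By Theorem \ref{th:main} we have $T(Q)=\overline\Omega$ for a $\varrho$-John domain $\Omega$. The open set $T^{-1}(\R^n\setminus E)$ is negligible and therefore empty, so $\Omega\subset E$. Finally, $|\Omega|=|T(Q)|\ge\mu_n(Q)$.
\end{proof}

Part (ii) with $\vartheta=\frac14$ applies to the domains of Example \ref{ex:sieve}, rescaled to unit volume. For large $k$, a subdomain containing three quarters of the volume extends to distance at least $\frac18$ on both sides of the perforated hyperplane, and its John constant is at most $C/k$. Hence the uniform measures on these domains are not images of $\mu_n$ under maps with uniformly bounded Lipschitz constants.

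We close with an application to random matching. For probability measures $\mu,\nu$ let $W_\infty(\mu,\nu)$ be the infimum, over all couplings, of the essential supremum of $|x-y|$. Set $r_N=(\log N)^{3/4}N^{-1/2}$ if $n=2$ and $r_N=(\log N)^{1/n}N^{-1/n}$ if $n\ge3$. By the theorems of Leighton and Shor \cite{LS} and of Shor and Yukich \cite{SY}, the empirical measure of $N$ independent uniform points in $[0,1]^n$ has $W_\infty$-distance at most $C(n)r_N$ from $\Leb_{[0,1]^n}$ with probability tending to one. Garc\'ia Trillos and Slep\v{c}ev \cite{GS} extended this to Lipschitz domains and to densities bounded above and below. For the uniform density the John condition is enough.

\begin{corollary}
Let $\Omega$ be a $\varrho$-John domain with $|\Omega|=1$, and let $\nu_N$ be the empirical measure of $N$ independent uniform points in $\Omega$. Then $W_\infty(\nu_N,\Leb_\Omega)\le C(n,\varrho)\,r_N$ with probability tending to one as $N\to\infty$.
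\end{corollary}

\begin{proof}
The points can be realized as the images of independent uniform points in $[0,1]^n$ under the map $f$ of Theorem \ref{th:param}. The image of a coupling under $f\times f$ is a coupling of the image measures, and distances increase at most by the factor $\Lambda$.
\end{proof}

\end{document}
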